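\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Lattice points]{On lattice points in large bodies\\ of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $k\ge2$ we prove that the lattice point remainder of a smoothly bounded body in $\R^d$ is $O(t^{d-k})$, unless the boundary is nearly tangent to algebraic hypersurfaces of degree less than $k$ along sets whose codimension is bounded in terms of $k$ alone. Both the exponent and the degree are best possible.
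\end{abstract}

\maketitle

\section{Introduction}

Let $\B\subset\R^d$ be a compact domain with $C^\infty$ boundary, and put
\[
P_\B(t)=\#(t\B\cap\Z^d)-\operatorname{vol}(\B)t^d,\qquad t\ge1.
\]
In the classical case $\B$ is convex and $\partial\B$ has nonzero Gaussian curvature. The bound expected there in high dimensions is $O(t^{d-2})$, which is the true order for balls. For ellipsoids it was proved by Bentkus and G\"otze \cite{BG} when $d\ge9$ and by G\"otze \cite{Gotze} when $d\ge5$.

For general convex bodies with nonzero curvature, Hlawka \cite{Hlawka} obtained $O(t^{d-2+2/(d+1)})$. His exponent was lowered by Kr\"atzel and Nowak \cite{KN}, by M\"uller \cite{Muller}, and by Guo \cite{Guo}, who replaced $2/(d+1)$ by $(d^2+3d+8)/(d^3+d^2+5d+4)$ for $d\ge4$. We refer to \cite{IKKN} for a survey.

The ball, however, is a very special body. Its remainder is large because $|x|^2$ is an integer at every lattice point. For the same reason a rational hypersurface of degree $k$ produces a remainder as large as $t^{d-k}$. Lattice points on such hypersurfaces in many variables were counted by Birch \cite{Birch} and Schmidt \cite{Schmidt}, and the remainder for special algebraic bodies was studied in \cite{BG2}. We show that in high dimensions algebraic hypersurfaces of low degree are the only source of a large remainder.

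Let $\mathbf n$ be the outer unit normal of $\partial\B$. For a real polynomial $p$ and $0<\eta<1$ let
\[
E(p,\eta)=\{x\in\partial\B:\ |p(x)|+|Dp(x)-\mathbf n(x)|\le\eta\}.
\]
This is the set on which $\partial\B$ is tangent to $\{p=0\}$ up to an error $\eta$. We define the \emph{contact index} $\iota_k(\B)$ to be the supremum of all $\rho$ such that
\[
\operatorname{area}E(p,\eta)=O(\eta^\rho)
\]
uniformly for $p$ in any bounded set of polynomials of degree less than $k$. Tangency along a submanifold of codimension $\rho$ in $\partial\B$ forces $\iota_k(\B)\le\rho$. So the index measures the codimension of the sets of near tangency.

\begin{theorem}\label{main}
For every integer $k\ge2$ there is a number $\rho(k)$, independent of $d$, such that
\[
P_\B(t)=O(t^{d-k})
\]
whenever $\iota_k(\B)>\rho(k)$. The implied constant depends on $\B$ and $k$.
\end{theorem}

Thus a remainder which is not $O(t^{d-3})$ always comes from contact with quadrics, one which is not $O(t^{d-4})$ comes from contact with hypersurfaces of degree at most three, and so on. The theorem requires no convexity, no pointwise curvature condition and no Diophantine condition. Its hypothesis can be checked in the following cases.

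\begin{corollary}\label{cor}
Let $k\ge2$ and let $d$ be sufficiently large in terms of $k$. Then $P_\B(t)=O(t^{d-k})$
\begin{enumerate}
\item[(i)] for all $\B$ in a $C^\infty$ open and dense set of bodies;
\item[(ii)] if $F=0$ and $DF\ne0$ on $\partial\B$, where $F$ is a real polynomial of degree $k$ whose leading form is nonsingular over $\mathbb C$;
\item[(iii)] if $k=2$ and $\B$ is convex with nonzero Gaussian curvature.
\end{enumerate}
\end{corollary}

For large $d$, the classical conjecture is therefore the first case of Theorem~\ref{main}, and by (i) the usual body has a much smaller remainder than the ball. Examples at the end of Section~\ref{examples} show that neither the exponent nor the degree in the theorem can be lowered. Our value of $\rho(k)$ is very large, and we obtain nothing new in small dimensions.

The proof has two parts. The first is an estimate for exponential sums whose phase has nondegenerate derivatives of orders $2,\dots,k$ (Theorem~\ref{expsum}). Repeated Weyl differencing, as used in \cite{Muller,Guo}, loses a factor $t^{O_k(1/d)}$ because of the frequencies close to $t^{k-1}$. We remove this loss by differencing inside a thin shell about the surface, and then deforming the resulting parallelepipeds so that their vertices stay in the shell. The second part shows that these derivatives can degenerate on a large set only if $\iota_k(\B)$ is small (Proposition~\ref{rank}). Its main tool is Yomdin's quantitative Sard theorem \cite{Yomdin}.

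Several ideas are borrowed. The repulsion of large values of exponential sums in Claim~\ref{gap} follows Bentkus and G\"otze \cite{BG} and Rydin Myerson \cite{RM}. Lemma~\ref{affine} adapts Lovett's proof \cite{Lovett} that analytic rank is subadditive. Differencing relative to a sparse set is familiar from \cite{GT1}, and the use of random linear restrictions of a form of high rank from \cite{KZ}. Theorem~\ref{main} itself is an analogue, for smooth hypersurfaces, of the principle that a biased polynomial has low rank \cite{Schmidt,GT2}.

\medskip

{\it Notation:} We write $e(\theta)=\exp(2\pi i\theta)$ and $[k]=\{1,\dots,k\}$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector, the operator norm of a multilinear map, or the measure of a set, and $\|x\|$ is the distance from $x$ to the nearest lattice point. The derivative $D^jf(y)$ is regarded as a symmetric $j$-linear form. If $T$ is a $j$-linear form and $u=(u_1,\dots,u_{j-1})$, then $T[u]$ is the vector representing $T(u_1,\dots,u_{j-1},\cdot)$, and $W^*T$ is the pullback of $T$ by a linear map $W$. Averages are denoted by $\E$. For a cube or ball $Y$, $cY$ is the concentric dilate. We fix a smooth $\chi\ge0$ supported in the unit ball with $\int\chi=1$. The dependence of the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ is specified at the start of Sections~\ref{sums} and~\ref{nondeg}.

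\medskip

{\it Structure of the paper:} Section~\ref{sums} contains the estimates of exponential sums. In Section~\ref{nondeg} we pass from the contact index to the nondegeneracy of derivatives. Theorem~\ref{main} is proved in Section~\ref{proof} and Corollary~\ref{cor} in Section~\ref{examples}. The appendix states Yomdin's theorem.

\section{Estimates of exponential sums}\label{sums}

Let $n$ be even. For a symmetric $j$-linear form $T$ on $\R^n$, $j\ge2$, let $\kappa(T)$ be the minimum, over unit vectors $u_1,\dots,u_{j-2}$, of the $(n/2)$th largest singular value of the matrix $T(u_1,\dots,u_{j-2},\cdot,\cdot)$. Clearly $|\kappa(T)-\kappa(T')|\le|T-T'|$. Integrating first in $u_{j-1}$, and using that $|u_i|^{-n/2}$ is locally integrable, we get
\begin{equation}\label{sublevel}
\meas\{u\in[-1,1]^{n(j-1)}:|T[u]|\le\eta\}\le C_{n,j}\,(\eta/\kappa(T))^{n/2}.
\end{equation}

Fix $k\ge2$ and $0<\sigma\le1/2$. Let $f,w$ be real smooth functions on $\R^n$, with $w$ supported in $\{|y|\le\sigma\}$, such that
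\begin{gather}
|D^\ell w|+|D^{\ell+1}f|\le C_\ell\,\sigma^{-\ell-1}\quad\text{for all }\ell\ge0,\label{upper}\\
\kappa(D^jf(y))\ge\sigma\quad\text{for }2\le j\le k,\ |y|\le4\sigma.\label{lower}
\end{gather}
Put $g(x)=tf(x/t)$. Let $\psi$ be supported in $[1/2,2]$, with Lipschitz constant at most $1$. We shall estimate
\[
S=\sum_{h\in\Z}\psi(h/H)\sum_{x\in\Z^n}w(x/t)\,e(hg(x)),\qquad 1\le H\le t^{k-1}.
\]

We choose an integer $A$ large in terms of $k$, and then $n$ large in terms of $k$ and $A$. Five scales are defined by
\[
U=Z^A,\quad Q=U^A,\quad L=Q^A,\quad N=L^A,\quad t=N^A.
\]
In this section implied constants have the form $C\sigma^{-C'}$, where $C'$ depends only on $k,A,n$, and $C$ may also depend on the $C_\ell$. We may assume that $Z$ exceeds all of them, since otherwise $t\lesssim1$ and there is nothing to prove. The exponent $c_k$ depends on $k$ only, and not on $A$ or $n$. A quantity is \emph{negligible} if it is $O(t^{-B})$ with $B$ as large as we please once $n$ is large enough. For instance $Z^{-n/2}$ is negligible.

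We call $T$ \emph{nondegenerate} if $\kappa(T)\gtrsim|T|>0$. For $V=(V_1,V_2,\dots)$ we denote by $\Pr_V$ the proportion among tuples of vectors $u_i\in\Z^n$ with $|u_i|_\infty\le V_i$. A single number in place of $V$ means that all $V_i$ equal that number. If $T$ is nondegenerate and all $V_i\ge X\ge1$, then replacing each lattice point by a unit cube in \eqref{sublevel} gives
\begin{equation}\label{discrete}
\Pr\nolimits_V\big(|T[u]|\lesssim|T|V_1\cdots V_{j-1}/X\big)\lesssim X^{-n/2}.
\end{equation}

\begin{lemma}\label{affine}
Let $F_1,\dots,F_m$ be boundedly many vector valued functions of $(u_1,\dots,u_i)$, affine in each variable, with multilinear parts $F_a^*$. If $1\le V'_l\le V_l$ for all $l$, then
\[
\prod_{a=1}^m\Pr\nolimits_V(\|F_a(u)\|\le\eta)\lesssim\Pr\nolimits_{V'}(\|F_a^*(u)\|\le2^i\eta\text{ for all }a).
\]
The same holds with $|\cdot|$ in place of $\|\cdot\|$.
\end{lemma}

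\begin{proof}
Translate the arguments of the $F_a$ by independent random integer tuples from the doubled box. For some choice of the translations, the proportion of $u$ satisfying all $m$ translated inequalities is $\gtrsim$ the left side. Now fix $u_2,\dots,u_i$, choose a cube of side $V_1'$ containing as many solutions $u_1$ as possible, and subtract one of these solutions from each of them. This replaces every function by its linear part in $u_1$, doubles $\eta$, and loses a bounded factor in the proportion. Repeat for the other variables.
\end{proof}

A \emph{cylinder function} of $(a_1,\dots,a_j)$ is a product $b=b_1\cdots b_j$ in which $b_i\lesssim1$ does not depend on $a_i$. When $j\ge2$, linear phases are cylinder functions. Hence, by Fourier inversion, an amplitude whose Fourier transform has $L^1$ norm $\lesssim1$ may be inserted in the next two results.

\begin{lemma}[Weyl's inequality]\label{weyl}
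Let $2\le j\le k$ and $V_i\ge Z$. Let $\E_a$ be the average over $a_1,\dots,a_j\in\Z^n$ with weight proportional to $\prod\chi(a_i/V_i)$. Suppose that $D_{a_1}\cdots D_{a_j}\Phi=T+E(a)$ for $|a_i|\le V_i$, where $T$ is a fixed $j$-linear form and
\[
|D^\ell_{a_j}E|\lesssim(V_1\cdots V_j)^{-1}V_j^{-\ell},\qquad0\le\ell\le n.
\]
Then for every cylinder function $b$,
\[
|\E_a\,b(a)e(\Phi(a))|^{2^j}\lesssim\Pr\nolimits_V(\|T[u]\|\le1/V_j).
\]
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality, applied once in each variable, gives
\begin{equation}\label{box}
|\E_a\,b(a)e(\Phi(a))|^{2^j}\lesssim\E_{a,a'}\,e(\square\Phi).
\end{equation}
Here $\square\Phi$ is the alternating sum of the $2^j$ values of $\Phi$ obtained by putting $a_i$ or $a_i'$ in each slot. We have $\square\Phi=T(a-a')+\mathcal E$ with $D_{a_j}^\ell\mathcal E\lesssim V_j^{-\ell}$ for $\ell\le n+1$. By summation by parts, the average over $a_j$ is $\lesssim(1+V_j\|T[a-a']\|)^{-n-1}$. Divide $\R^n/\Z^n$ into cubes of diameter comparable to, and at most, $2^{-j}/V_j$. By Lemma~\ref{affine}, $T[a-a']$ lies in any given cube with probability $\lesssim\Pr_V(\|T[u]\|\le1/V_j)$. Now sum over the cubes.
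\end{proof}

\begin{proposition}[The $j$th derivative test]\label{test}
Let $2\le j\le k$ and
\[
Z^2\le V_i\le t/Z,\qquad|\lambda|\le Z^{-2k},\qquad|\lambda|V_1\cdots V_j\ge Z.
\]
Suppose that the derivatives of $\tilde f-f$ are $\lesssim1/Z$. Then for every $x\in\R^n$ with $|x|\le3\sigma t$ and every cylinder function $b$,
\[
(V_1\cdots V_j)^{-n}\sum_{|a_i|\lesssim V_i}b(a)\,e\Big(\lambda t^j\tilde f\Big(\frac{x+a_1+\dots+a_j}{t}\Big)\Big)
\]
is negligible.
\end{proposition}

\begin{proof}
Choose $V_i'\in[Z^2,V_i]$ with $|\lambda|V_1'\cdots V_j'=Z$. Put the restrictions on the $a_i$ into $b$, replace $a$ by $a+a'$, and average over $a'$ at the scales $V_i'$. For fixed $a$, Lemma~\ref{weyl} applies with the nondegenerate form $T=\lambda D^j\tilde f((x+\sum a_i)/t)$, because $V'_i/t\le1/Z$. In the resulting count $|T[u]|\lesssim Z/V_j'\le1/Z$, so $\|T[u]\|=|T[u]|$. Finally use \eqref{discrete} with $X=Z$.
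\end{proof}

We next count parallelepipeds on whose vertices $g$ is nearly integral. For $v=(v_1,\dots,v_k)$ and $I\subset[k]$, let $v_I=\sum_{i\in I}v_i$, and let $\Delta_I$ be the iterated difference with steps $v_i$, $i\in I$. Let $\E_v$ be the uniform average over $v_i\in\Z^n$ with $|v_i|_\infty\le2L$. Put
\[
\delta_i=L^it^{1-i},\qquad\delta=\delta_k,\qquad\A_j=\prod_{I\subset[j],\ |I|\ge2}\delta_{|I|}^{-1},\qquad r=2^k-2.
\]
For $I\ne\emptyset$ define
\[
\Gamma_I(y,v)=\delta_{|I|}^{-1}\,\Delta_Ig(ty)=D^{|I|}f(y)\big((v_i/L)_{i\in I}\big)+O(L/t).
\]
The derivatives of the error term in $y$ and $v/L$ are also $O(L/t)$. Let $\Gamma=(\Gamma_I)_{I\ne\emptyset,[k]}\in\R^r$, and let $\mu(y,v)$ be the least of the $r$ singular values of $D_y\Gamma$.

\begin{lemma}\label{volume}
If $R\subset\R^r$ is measurable and $|R|\ge t^{-kr}$, then
\[
\E_v\int_{|y|\le3\sigma}\one_R(\Gamma(y,v))\big(1+\min(\mu^{-1},Q)\big)\,dy\lesssim|R|.
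\]
\end{lemma}

\begin{proof}
We first show that for $|y|\le4\sigma$ and $1\le q\le Q$,
\begin{equation}\label{mu}
\E_v\,\one\{\mu(y,v)\lesssim1/q\}\lesssim q^{r-n/2}.
\end{equation}
If $\mu\lesssim1/q$, then for some $(\beta_I)$ in a $(1/q)$-net of the unit sphere of $\R^r$,
\[
\Big|\sum_I\beta_ID^{|I|+1}f(y)[(v_i/L)_{i\in I}]\Big|\lesssim1/q.
\]
Fix $(\beta_I)$ and choose $I$ to maximize $\Lambda^{|I|}|\beta_I|$, where $\Lambda\lesssim1$ is large. Fix $v_i$ for $i\notin I$. The sum is affine in each of the remaining variables. Its multilinear part is given by a symmetric form $\beta_I(D^{|I|+1}f(y)+O(1/\Lambda))$, which is nondegenerate of norm $\asymp1$. By Lemma~\ref{affine} and \eqref{discrete} the inequality has probability $\lesssim q^{-n/2}$. This proves \eqref{mu}.

Now fix $v$ and a dyadic $q$ with $1\le q\le Q$. Cover the set where $1/q<\mu\le2/q$ (or $\mu>1$, if $q=1$) by boundedly overlapping balls of small radius $\asymp1/q$ centred in it. Slice each ball by $r$-planes parallel to the row space of $D_y\Gamma$ at its centre. On each slice $|\Gamma(y)-\Gamma(y')|\ge|y-y'|/2q$. So the proportion of the ball on which $\Gamma\in R$ is $\lesssim q^{2r}|R|$. As $\mu\lesssim1/q$ on the balls, \eqref{mu} shows that they contribute $\lesssim q^{3r+1-n/2}|R|$, which is summable in $q$. The remaining set, where $\mu\le2/Q$, contributes a negligible amount.
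\end{proof}

For real $\varphi$ in a bounded subset of $C_c^\infty(-2,2)$, put
\[
\nu(\theta)=\delta^{-1}\sum_{m\in\Z}\varphi\Big(\frac{\theta-m}{\delta}\Big),\qquad
\N(y,v)=\int_0^1\prod_{I\subset[k]}\nu\big(g(ty+v_I)+c\big)\,dc.
\]
Since $g(x+v_I)=\sum_{I'\subset I}\Delta_{I'}g(x)$, the quantity $\N$ is a function of $\Gamma$ and $\Gamma_{[k]}$ alone. It vanishes unless $\Gamma$ lies in
\[
R=\{\gamma\in\R^r:\ |\gamma|\lesssim1,\ \|\delta_{|I|}\gamma_I\|\le2^{k+1}\delta\text{ for all }I\},
\]
and $|R|\asymp\delta^{r+1}\A_k$. Hence
\begin{equation}\label{size}
|\N|+|\partial\N/\partial\Gamma_{[k]}|\lesssim\delta^{-r-1}\one_R(\Gamma)\asymp\A_k|R|^{-1}\one_R(\Gamma).
\end{equation}
From now on $\Omega=\{|y|\le2\sigma\}$ and $\E_x=N^{-n}\sum_{x\in\Z^n}$.

\begin{proposition}[Counting parallelepipeds]\label{count}
For fixed $\chi_1\in C_c^\infty(\R^n)$, the difference
\[
\E_x\,\chi_1\Big(\frac{x-ty}{N}\Big)\prod_{I\subset[k]}\nu(g(x+v_I))-\int\chi_1(\xi)\,\N\Big(y+\frac{N\xi}{t},v\Big)\,d\xi
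\]
is negligible in the norm $\E_v\int_\Omega|\cdot|\,dy$.
\end{proposition}

\begin{proof}
Expand each factor $\nu$ in its Fourier series. Frequencies beyond $Z/\delta$ are negligible. There remain $O(t^{c_k})$ terms $e(\Phi(x,v))$ with bounded coefficients, where
\[
\Phi=\sum_{I\subset[k]}h_I\Delta_Ig(x),\qquad h_I\in\Z,\quad|h_I|\lesssim Z/\delta.
\]
The expansion of $\N$ consists of the terms with $h_\emptyset=0$. Put $G_I=|h_I|(L/t)^{|I|}$.

{\bf Case 1.} Every $G_I$ is at most $1/Z$. Then $h_\emptyset=0$ and $D_x^\ell\Phi\lesssim Z^{-1}t^{1-\ell}$ for $\ell\ge1$. By Poisson summation and integration by parts, the sum over $x$ differs negligibly from the corresponding integral.

{\bf Case 2.} Some $G_I$ exceeds $1/Z$. We show that
\begin{equation}\label{mode}
\E_v\int_\Omega\Big|\E_x\,\chi_1\Big(\frac{x-ty}{N}\Big)e(\Phi(x,v))\Big|\,dy
\end{equation}
is negligible. The argument applies to every translate of $\Z^n$, so it also disposes of the integral.

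Choose $I$ to maximize $Z^{|I|}G_I$. Then $G_I\ge Z^{-k-1}$, and $I\ne[k]$ because $G_{[k]}\lesssim Z/t$. Fix $v_i$ for $i\notin I$, and define $\tilde f$ by
\[
h_I\,t\tilde f(x/t)=\sum_{I'\supset I}h_{I'}\Delta_{I'\setminus I}\,g(x).
\]
The derivatives of $\tilde f-f$ are $\lesssim\max_{I'\supsetneq I}G_{I'}/G_I\le1/Z$. Moreover $\Phi$ equals $h_It\tilde f((x+v_I)/t)$ plus terms each of which omits some $v_i$ with $i\in I$. Let $j$ be the least integer $\ge\max(2,|I|+1)$ for which $\lambda=h_It^{1-j}$ satisfies $|\lambda|\le Z^{-2k}$. Then $j\le k$, as $|h_I|t^{1-k}\lesssim ZL^{-k}$.

Write $ty=x_0+\theta$ with $x_0\in\Z^n$ and $\theta\in[0,1)^n$, fix $\theta$, and put $x=x_0+u$. Remove the absolute value in \eqref{mode} by a bounded factor independent of $u$. Then replace $x_0$ by $x_0+a_1+\dots+a_{j-|I|-1}$ and average over $|a_l|\le t/Z$. For fixed $x_0$ we obtain a sum as in Proposition~\ref{test}, in the $j$ variables $u$, $v_i$ $(i\in I)$ and $a_l$. If $j=|I|+1$, then $|\lambda|V_1\cdots V_j=G_IN\ge Z$. Otherwise $|\lambda|\ge Z^{-2k}/t$, and this product is at least $NZ^{-2k-1}\ge Z$. So Proposition~\ref{test} applies.
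\end{proof}

We come to the main estimate. Near a given point only a few short ranges of $h$ contribute to $S$. The sum over one such range is a sum over a thin shell, and $k$ differencing steps turn it into a sum over parallelepipeds in the shell. By Proposition~\ref{count} their base point may be treated as a continuous variable. We can then change the edges by short lattice vectors and move the base point so as to stay in the shell. This produces Weyl sums whose leading form is a multiple of $D^kf$ plus a form of low rank, and these can be large only for a sparse set of multiples.

\begin{theorem}\label{expsum}
There is an even $n=n(k)\ge9k$ such that, under \eqref{upper} and \eqref{lower},
\[
|S|\le C\sigma^{-C'}t^nK^{-2},\qquad\text{where }K=t^{k-1}/H.
\]
Here $C'$ depends only on $k$, and $C$ depends only on $k$ and the $C_\ell$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{expsum}]
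Suppose first that $K\ge2Z^{2k}$. For each $h$ take the least $j\ge2$ with $\lambda=ht^{1-j}\le Z^{-2k}$. Then $j\le k$ and $\lambda\ge Z^{-2k}/t$. Replace $x$ by $x+a_1+\dots+a_j$ and average over $|a_i|\le t/Z$. Proposition~\ref{test} shows that $S$ is negligible. So we assume that $K<2Z^{2k}$.

\medskip

{\bf Step 1. Localization.} Put $\chi_y(x)=\chi((x-ty)/N)\,w(x/t)$ and $T_y=D^kf(y)$. Then
\[
S=t^n\int_\Omega\sum_h\psi(h/H)\,\E_x\chi_y(x)e(hg(x))\,dy.
\]
Call $(y,s)$ \emph{resonant} if $h=st^{k-1}$ is an integer in $[H/2,2H]$ and $|\E_x\chi_y(x)e(hg(x))|\ge t^{-2k}$. If we replace $x$ by $x+a_1+\dots+a_k$ and apply Lemma~\ref{weyl} at the scale $N$, we see that every resonant pair satisfies
\begin{equation}\label{resonant}
\Pr\nolimits_N(\|sT_y[u]\|\le1/N)\gtrsim t^{-k2^{k+1}}.
\end{equation}
Call $(y,h)$ \emph{active} if $h\in\Z$ and $|h-st^{k-1}|\le1/\delta$ for some resonant $(y,s)$.

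Take an even $\vartheta\ge0$ in $C_c^\infty(-1,1)$, normalized so that $\delta\sum_l\vartheta(\delta l)=1$. Replace $h$ by $h+l$ and average over $l$ with the weight $\delta\vartheta(\delta l)$. The inactive pairs $(y,h)$ contribute $O(t^nHt^{-2k})$, which is acceptable. For the active pairs we use Fourier inversion for $\psi$, noting that $\int|\hat\psi|\lesssim1$, together with
\[
\sum_l\vartheta(\delta l)e(l\theta)=\delta^{-1}\sum_m\hat\vartheta\Big(\frac{\theta-m}{\delta}\Big),\qquad
\hat\vartheta=\sum_{i\in\Z}\frac{\varphi_i(\cdot-i)}{1+i^2}.
\]
Here the $\varphi_i$ are real and form a bounded subset of $C_c^\infty(-2,2)$. Thus it suffices to prove
\begin{equation}\label{goal}
\delta\sum_h\int_{(y,h)\text{ active}}|\Sigma_0(y,h)|\,dy\lesssim K^{-2},
\end{equation}
where
\[
\Sigma_0(y,h)=\E_x\phi_0(x),\qquad\phi_0(x)=\chi_y(x)\,\nu(g(x))\,e(hg(x)).
\]
In this reduction a constant, independent of $y$ and $h$, has been added to $g$. It affects neither the hypotheses nor the resonant pairs.

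\medskip

{\bf Step 2. Differencing in the shell.} Below, $\m(y)$ denotes a nonnegative function, independent of $h$, with $\int_\Omega\m\lesssim1$. It may change from line to line.

Put $\phi_{j+1}(x)=\phi_j(x+v_{j+1})\overline{\phi_j(x)}$. Let each $v_i$ be the difference of two independent uniform points of $[0,L]^n\cap\Z^n$, and let $\varpi(v)$ be the density of $v$ with respect to $\E_v$. The function $\varpi$ is bounded, is supported where $|v_i|_\infty\le L$, and has Lipschitz constant $O(1/L)$. Put $\Sigma_j=\E_v\varpi(v)\E_x\phi_j(x)$.

For $0\le j<k$ let $\omega_j(y)$ be the $\E_v\varpi\,\E_x$ measure of the set
\begin{equation}\label{support}
|x-ty|\le2N,\qquad\|\Delta_Ig(x)\|\lesssim\delta_{|I|+1}\quad(\emptyset\ne I\subset[j]).
\end{equation}
The average of $\phi_j(x+a)$ over $a\in[0,L]^n\cap\Z^n$ vanishes outside this set. Hence the Cauchy--Schwarz inequality gives $|\Sigma_j|^2\le\omega_j\Sigma_{j+1}$, and $\Sigma_{j+1}\ge0$ because it is a mean square. The conditions on $\Delta_Ig$ in \eqref{support} persist, with larger constants, when $x$ moves by $O(1)$. They confine $\Gamma(x/t,v)$ to a set of measure $\asymp\A_j^2/\A_{j+1}$. By Lemma~\ref{volume}, $\int_\Omega\omega_j\lesssim\A_j^2/\A_{j+1}$. Therefore $|\Sigma_j/\A_j|^2\le\m\,\Sigma_{j+1}/\A_{j+1}$, and
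\begin{equation}\label{cs}
|\Sigma_0|^{2^k}\le\m^{2^k-1}\,\Sigma_k/\A_k.
\end{equation}

Let $s$ be real with $|s|\lesssim1$ and $|h-st^{k-1}|\le1$. On the support of $\chi_y$ we have $h\Delta_{[k]}g(x)=sT_y(v)+O(1/L)$ and
\[
\prod_I\chi_y(x+v_I)=\Big(w(y)\chi\Big(\frac{x-ty}{N}\Big)\Big)^{2^k}+O(1/L).
\]
We apply Proposition~\ref{count} to the main term. For the errors we apply it to nonnegative majorants of $|\varphi|$ and of the cut-off, and then use \eqref{size} and Lemma~\ref{volume}. Writing $y'=y+N\xi/t$, we get
\begin{equation}\label{model}
\begin{split}
\Sigma_k(y,h)={}&w(y)^{2^k}\int\chi(\xi)^{2^k}\,\E_v\varpi(v)\N(y',v)e(sT_y(v))\,d\xi\\
&+O(\A_k\m(y)/L).
\end{split}
\end{equation}

\medskip

{\bf Step 3. Cells.} Divide $\R^n$ into cubes $Y$, and $\R$ into intervals $J$, of side $1/U$. An active pair $(y,h)$ \emph{belongs} to the cell $Y\times J$ if $y\in Y$ and $h/t^{k-1}\in J$. We keep only the cells to which some active pair belongs. For these, $3Y\subset\Omega$ and $s\asymp1/K$ on $J$.

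\begin{claim}\label{graph}
For each cell and each affine $r$-plane $\Pi\subset\R^n$ there is a smooth function $s_\Pi$ on $\Pi\cap3Y$, with derivatives $\lesssim1$ and values within $O(1/U)$ of $J$, such that
\[
|s-s_\Pi(y)|\le L^{-k}
\]
for every resonant $(y,s)$ with $y\in\Pi\cap Y$ and $s\in3J$.
\end{claim}

Let $M$ be an integer depending only on $k$, to be determined in Step~4. A $k$-linear form $P$ is \emph{$q$-split} if it is a sum of at most $M$ products, each of two multilinear forms of norm at most $q$ in complementary nonempty sets of the $k$ variables. Define
\[
\beta(Y,J)=\sup\ q^{-2M}\Pr\nolimits_U\big(\|(sT_y+P)[u]\|\le1/U\big),
\]
where the supremum is over $(y,s)$ within $O(1/U)$ of the cell, $q\ge1$, and $q$-split $P$.

\begin{claim}\label{gap}
Let $\gamma>0$. If $n$ is large in terms of $k$ and $\gamma$, then $\sum_J\beta(Y,J)^\gamma\lesssim K^{-2}$ for every $Y$.
\end{claim}

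Both claims are proved after the theorem.

\medskip

{\bf Step 4. Moving the parallelepipeds.} Fix a cell and a plane $\Pi$, and put $\beta=\beta(Y,J)$. Since $t^{k-1}L^{-k}=1/\delta$, Claim~\ref{graph} shows that every active pair which belongs to the cell and has $y\in\Pi$ satisfies
\begin{equation}\label{few}
h=\lfloor t^{k-1}s_\Pi(y)\rfloor+l,\qquad|l|\le3/\delta.
\end{equation}
Fix such an $l$ and fix $\xi$. Put $s(y)=s_\Pi(y)+l/t^{k-1}$. Let $\alpha\ge0$ be supported in $2Y$, equal to $1$ on $Y$, and Lipschitz with constant $O(U)$. Consider
\[
\mathcal I=\E_v\varpi(v)\int_\Pi\alpha(y)w(y)^{2^k}\N(y',v)\,e(s(y)T_y(v))\,dy.
\]
Let $\mu_\Pi(y,v)$ be the least singular value of the derivative of $\Gamma(y',v)$ along $\Pi$, and put $q_\Pi=1+\min(\mu_\Pi^{-1},Q)$. We shall prove, with some $\gamma=\gamma(k)>0$, that
\begin{equation}\label{plane}
\mathcal I\lesssim(\beta^\gamma+Q^{-1/2})\,\frac{\A_k}{|R|}\,\E_v\int_{\Pi\cap3Y}\one_R(\Gamma(y',v))\,q_\Pi^{1/2}\,dy.
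\end{equation}

By \eqref{size} we may insert in $\mathcal I$ the factor $\zeta=\min(1,\max(0,Q\mu_\Pi-1))$, because $q_\Pi\ge Q/2$ wherever $\zeta\ne1$. Let $u=(u_1,\dots,u_k)$ with $|u_i|\le U$. If $y\in\Pi\cap\frac52Y$ and $\mu_\Pi(y,v)>1/2Q$, the inverse function theorem gives a unique $y_u\in\Pi$ with $|y_u-y|\lesssim QU/L$ and
\begin{equation}\label{move}
\Gamma(y_u',v+u)=\Gamma(y',v).
\end{equation}
The map $y\mapsto y_u$ has Jacobian $1+O(Q^{c_k}/L)$. It is injective, because $\Gamma$ is injective on the ball of radius $Q^{-2}$ in $\Pi$ about each such $y$. The same construction with $-u$ shows that its image contains the support of $\alpha\,\zeta(\cdot,v+u)$.

For integral $u$ we now substitute $(y_u,v+u)$ for $(y,v)$ in $\mathcal I$. The factors $\varpi,\alpha,w,\zeta$ and the quantity $\Gamma_{[k]}$ change by $O(Q^{c_k}/L)$, while $\Gamma$ does not change at all. By \eqref{size}, these changes are acceptable in \eqref{plane}. So, on averaging over $u$ at the scale $U$, we may replace $e(s(y)T_y(v))$ in $\mathcal I$ by
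\[
\E_u\,e(\Phi(u)),\qquad\Phi(u)=s(y_u)\,T_{y_u}(v+u).
\]

By \eqref{move}, the derivatives of $y_u$ with respect to $u/L$, up to order $k+1$, are $\lesssim q_\Pi^{c_k}$. Hence $\Phi$ differs from its Taylor polynomial of degree $k$ by $O(1/Q)$. We assert that
\begin{equation}\label{split}
D_{u_1}\cdots D_{u_k}\Phi(0)=s(y)T_y+P,
\end{equation}
where $P$ is $q$-split for some $q\lesssim q_\Pi^{c_k}$.

To see this, note that the left side is also the mixed derivative of $L^{-k}\Phi$ in the variables $u_i/L$. Write $D_I$ for the mixed derivative in those of these variables with $i\in I$. Apply the chain rule, using $r$ coordinates on $\Pi$. The term in which $y_u$ is not differentiated is $s(y)T_y$. Every other term contains a coordinate of some $D_Iy_u$, $I\ne\emptyset$, as a factor. If $I\ne[k]$, it is a product of the required kind. It remains to treat $D_{[k]}y_u$. Apply $D_{[k]}$ to \eqref{move}. Each component of $\Gamma$ omits at least one $v_i$, so the term in which $y_u$ is not differentiated vanishes. Solving for $D_{[k]}y_u$ therefore expresses its coordinates as sums of products of the required kind. The number of products depends only on $k$ and $r$. This determines $M$ and proves \eqref{split}.

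By Lemma~\ref{weyl} and the definition of $\beta$,
\[
\E_u\,e(\Phi(u))\lesssim\min(1,q^{2M}\beta)^{2^{-k}}+Q^{-1}\lesssim q_\Pi^{1/2}\beta^\gamma+Q^{-1}
\]
if $\gamma$ is small in terms of $k$. This gives \eqref{plane}.

\medskip

{\bf Step 5. Summation.} Integrate \eqref{plane} over all parallel translates of $\Pi$, and average over the direction of $\Pi$ with respect to the rotation invariant measure. We have $\mu_\Pi\ge\mu(y',v)|\det\pi|$, where $\pi$ is the orthogonal projection from that direction to the row space of $D_y\Gamma$. The mean of $|\det\pi|^{-1/2}$ is finite, since the determinant of a square Gaussian matrix has finite negative moments of every order less than $1$. So the mean of $q_\Pi^{1/2}$ is $\lesssim1+\min(\mu^{-1},Q)$, and Lemma~\ref{volume} applies.

Write $\int_{Y\times J}$ for $\delta\sum_h\int dy$ taken over the active pairs belonging to the cell. As $\Sigma_k\ge0$, we may enlarge this set of pairs to all those in \eqref{few}, weighted by $\alpha$. Then \eqref{model} and \eqref{plane} yield
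\[
\int_{Y\times J}\Sigma_k/\A_k\lesssim(\beta^\gamma+Q^{-1/2})\int_{3Y}\m,
\]
with $\m$ independent of the cell. By \eqref{few} we also have $\int_{Y\times J}\m\lesssim\int_Y\m$. Hence \eqref{cs} and H\"older's inequality give
\[
\int_{Y\times J}|\Sigma_0|\lesssim\big(\beta(Y,J)^\gamma+Q^{-1/2}\big)^{2^{-k}}\int_{3Y}\m.
\]
Sum over the $O(U)$ intervals $J$, using Claim~\ref{gap}, and then over $Y$. The result is $\lesssim K^{-2}+UQ^{-2^{-k-1}}\lesssim K^{-2}$, which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Claim \ref{graph}]
Let $\mathcal X$ be the set of resonant pairs in question. If it is empty, take $s_\Pi$ constant. Otherwise fix $(y_0,s_0)\in\mathcal X$, and use orthonormal coordinates $z\in\R^r$ on $\Pi$ centred at $y_0$. Let $\ell=kA^2$, so that $U^\ell=L^k$. Let $m$ be the dimension of the space of polynomials in $z$ of degree at most $\ell$. Note that $m$ does not depend on $n$.

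Take any $(y_i,s_i)\in\mathcal X$, $1\le i\le m+1$. By \eqref{resonant} and Lemma~\ref{affine},
\begin{equation}\label{joint}
\Pr\nolimits_Z\big(\|s_iT_{y_i}[u]\|\lesssim1/N\text{ for }0\le i\le m+1\big)\gtrsim t^{-(m+2)k2^{k+1}}.
\end{equation}
We have $(s_iT_{y_i}-s_0T_{y_0})[u]\lesssim Z^{k-1}/U$, which is small. For $u$ as in \eqref{joint}, these vectors must therefore be $O(1/N)$. Given real numbers $c_i$ with $\sum|c_i|\le1$, put
\[
E=\sum c_iT_{y_i},\qquad\tau=\sum c_is_0/s_i,\qquad T=E-\tau T_{y_0}.
\]
Then $T=\sum c_is_i^{-1}(s_iT_{y_i}-s_0T_{y_0})$, so $T[u]\lesssim K/N$ for these $u$. If we had $|\tau|\ge2|E|/\sigma+K/N$, the form $T$ would be nondegenerate with $|T|\gtrsim K/N$. By \eqref{discrete} the left side of \eqref{joint} would then be $\lesssim Z^{-n/2}$, which is false for large $n$. Hence $\tau\lesssim|E|+K/N$. Expanding $T_y$ about $y_0$ to order $\ell$, we obtain
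\begin{equation}\label{dual}
\Big|\sum_ic_i\frac{s_0}{s_i}\Big|\le\Lambda\max_{|\alpha|\le\ell}\Big|\sum_ic_iz_i^\alpha\Big|+\Lambda U^{-\ell-1}
\end{equation}
for some $\Lambda\lesssim1$, where $\alpha$ runs over multi-indices.

Let $\mathcal P$ be the compact convex set of polynomials of degree at most $\ell$ whose coefficients have $\ell^1$ norm at most $\Lambda$. By \eqref{dual} and the minimax theorem, some $p\in\mathcal P$ satisfies $|p(z_i)-s_0/s_i|\le\Lambda U^{-\ell-1}$ for $1\le i\le m+1$. By Helly's theorem a single $p\in\mathcal P$ does so at all points of $\mathcal X$. In particular $p(0)=1+O(1/U)$, and so $p=1+O(1/U)$ on $\Pi\cap3Y$. The function $s_\Pi=s_0/p$ has the required properties.
\end{proof}

\begin{proof}[Proof of Claim \ref{gap}]
Let $T$ be a nondegenerate $k$-linear form with $|T|\asymp\tau\ge1/U$. Let $P=\sum_aP_aP_a'$ be a sum of at most $2M$ products as in Step~3, with $|P_a|,|P'_a|\le q_a$ and $q_a\ge1$. We first show that
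\begin{equation}\label{lowrank}
\Pr\nolimits_U\big(\|(T+P)[u]\|\lesssim1/U\big)\lesssim\tau^b\prod_aq_a^2,\qquad b=\frac{n/2-4M(k+1)}{k}.
\end{equation}
Put $V=\tau^{-1/k}$. We may assume that $V$ is large, and by Lemma~\ref{affine} we may replace $\Pr_U$ by $\Pr_V$. Label the factors so that $P_a$ does not involve the $k$th variable. Then $P[u]=\sum P_a(u)P_a'[u]$, and both factors are $O(q_aV^k)$. Divide the range of each $P_a(u)$ into $O(q_a^2V^{2k+2})$ intervals of length $q_a^{-1}V^{-k-2}$. Once these intervals are fixed, the inequality in \eqref{lowrank} implies
\[
\Big\|T[u]+\sum_ac_aP_a'[u]\Big\|\lesssim V^{-2}
\]
with constants $c_a$. Each $P_a'[u]$ omits one of $u_1,\dots,u_{k-1}$, so the multilinear part of this expression is $T[u]$. Also $T[u]\lesssim1/V$, so $\|T[u]\|=|T[u]|$. By Lemma~\ref{affine} and \eqref{discrete} the probability is $\lesssim V^{-n/2}$. Summing over the choices of intervals proves \eqref{lowrank}.

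Taking $T=sT_y$ gives $\beta(Y,J)\lesssim K^{-b}$. Next let $J,J'$ be at distance $\tau\ge\Lambda/U$, where $\Lambda\lesssim1$ is large. For $(y,s)$ and $(\tilde y,\tilde s)$ within $O(1/U)$ of the two cells, the form
\[
sT_y-\tilde sT_{\tilde y}=(s-\tilde s)\big(T_y+O(1/\Lambda)\big)
\]
is nondegenerate of norm $\asymp\tau$. Lemma~\ref{affine} and \eqref{lowrank} now give
\[
\beta(Y,J)\,\beta(Y,J')\lesssim\tau^b.
\]
Thus two intervals with $\beta\ge\eta$ are at distance either $\lesssim1/U$ or $\gtrsim\eta^{2/b}$. All the intervals lie in a bounded set, so there are $O(\eta^{-2/b})$ with $\beta\ge\eta$. Summing over dyadic $\eta\lesssim K^{-b}$, we obtain $\sum_J\beta^\gamma\lesssim K^{2-b\gamma}\le K^{-2}$ as soon as $b\gamma\ge4$.
\end{proof}

\section{Nondegeneracy of higher derivatives}\label{nondeg}

From now on implied constants may depend on $\B$, $d$ and $k$. What matters is that the exponents do not depend on $\B$ or $d$. Let $f\in C_c^\infty(\R^{d-1})$, and let $\D$ be a closed ball over which the graph of $f$ is a piece of $\partial\B$, with $\B$ lying below it. In this section $u_1,u_2,\dots$ range over $[-1,1]^{d-1}$ unless stated otherwise.

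\begin{lemma}\label{collision}
Uniformly for $G$ in a bounded subset of $C^\infty(\D,\R^{d-1})$,
\[
\begin{split}
&\big(\meas\{(y,u_1):|DG(y)u_1|\le\eta\}\big)^2\\
&\qquad\lesssim\eta^{-1}\meas\{(y,\tilde y)\in\D^2:|G(y)-G(\tilde y)|\le\eta\}.
\end{split}
\]
\end{lemma}

\begin{proof}
Raise to $\eta$ those singular values of $DG(y)$ which are smaller than $\eta$. Partition $\D$ according to the dyadic sizes $\lambda_1\ge\dots\ge\lambda_{d-1}\ge\eta$ of the resulting numbers. There are $O(\log^d(2/\eta))$ classes. A class $X$ contributes $\lesssim\theta|X|$ to the measure on the left, where $\theta=\prod(\eta/\lambda_i)\le1$. By Lemma~\ref{sard} with $\ell=2d$, the set $G(X)$ is covered by $O(\eta^{-1/2}\theta^{-1})$ sets of diameter $\eta$. By the Cauchy--Schwarz inequality the measure on the right is $\gtrsim\eta^{1/2}\theta|X|^2\ge\eta^{1/2}(\theta|X|)^2$. Now take the class with the largest value of $\theta|X|$.
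\end{proof}

\begin{lemma}\label{tensor}
If $\rho>0$ and $\iota_k(\B)>2^k(\rho+2)$, then for $2\le j\le k$,
\[
\meas\{(y,u_1,\dots,u_{j-1}):y\in\D,\ |D^jf(y)[u]|\le\eta\}\lesssim\eta^\rho.
\]
\end{lemma}

\begin{proof}
Put $\rho_j=2^{k+1-j}(\rho+1)-1$. We prove by induction on $j=1,\dots,k$ that
\begin{equation}\label{induction}
\meas\{(y,u):|D^j(f-q)(y)[u]|\le\eta\}\lesssim\eta^{\rho_j}
\end{equation}
uniformly for $q$ in any bounded set of polynomials of degree less than $k$.

For $j=1$, divide the set $\{|D(f-q)|\le\eta\}$ into $O(\eta^{-2})$ pieces, on each of which $f-q$ and $(1+|Df|^2)^{-1/2}$ are within $\eta$ of constants $c$ and $\lambda$. The graph over such a piece lies in $E(p,O(\eta))$, where $p(y,x_d)=\lambda(x_d-q(y)-c)$. Since $\iota_k(\B)>\rho_1+2$, this gives \eqref{induction}.

Assume \eqref{induction} for some $j<k$. Fix $u=(u_1,\dots,u_{j-1})$ and put $G(y)=D^j(f-q)(y)[u]$. Then
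\begin{align*}
DG(y)u_j&=D^{j+1}(f-q)(y)[u_1,\dots,u_j],\\
G(y)-G(\tilde y)&=D^j(f-q-\tilde q)(y)[u],
\end{align*}
where $\tilde q$ is the form of degree $j$ with $D^j\tilde q=D^j(f-q)(\tilde y)$. This form is bounded and does not depend on $u$. Apply Lemma~\ref{collision}, integrate in $u$, and use \eqref{induction} for each fixed $\tilde y$. By the Cauchy--Schwarz inequality we obtain \eqref{induction} for $j+1$, with the exponent $(\rho_j-1)/2=\rho_{j+1}$.
\end{proof}

\begin{lemma}\label{generic}
Let $n$ be even and $2\le j\le k$. In any bounded set of symmetric $j$-linear forms on $\R^n$,
\[
\meas\{T:\kappa(T)\le\eta\}\lesssim\eta^{n^2/8-nk}.
\]
\end{lemma}

\begin{proof}
If $\kappa(T)\le\eta$, then for one of $O(\eta^{-nk})$ fixed tuples of unit vectors, the matrix $T(u_1,\dots,u_{j-2},\cdot,\cdot)$ has at least $n/2$ eigenvalues of size $O(\eta)$. Lebesgue measure on symmetric matrices has density proportional to $\prod_{i<l}|\lambda_i-\lambda_l|$ in the eigenvalues. So bounded matrices of this kind form a set of measure $O(\eta^{n^2/8})$. The linear map from $T$ to the matrix is onto, because it is dual to multiplication by $u_1\cdots u_{j-2}$ in the symmetric algebra. By compactness it is onto uniformly in the tuple, and the lemma follows.
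\end{proof}

Let $n=n(k)$ be as in Theorem~\ref{expsum}. Define the Lipschitz function
\[
\sigma(y)=\max_{|W|\le1}\ \min_{2\le j\le k}\kappa(W^*D^jf(y)),
\]
where $W$ runs over linear maps from $\R^n$ to $\R^{d-1}$.

\begin{proposition}\label{rank}
Let $p\ge2^k$. If $\iota_k(\B)>2^k(pn^k+3)$, then
\[
\int_\D\sigma(y)^{-p}\,dy<\infty.
\]
\end{proposition}

\begin{proof}
Let $W$ be a random matrix with independent standard Gaussian entries. Fix $j$, put $T=D^jf(y)$, and let $\hat\mu_y(\xi)=\E\,e(\langle\xi,W^*T\rangle)$, where $\xi$ is a symmetric $j$-linear form on $\R^n$. Choose unit vectors $a_i\in\R^n$ with $\xi(a_1,\dots,a_j)=|\xi|$. The matrix $W$ has the same law as $W_0+k^{-1/2}\sum_iu_ia_i^{\mathsf T}$, where the $u_i$ are independent standard Gaussian vectors and $W_0$ is a suitable Gaussian matrix independent of them. Then $\langle\xi,W^*T\rangle$ equals $j!\,k^{-j/2}|\xi|\,T(u_1,\dots,u_j)$ plus terms each of which omits some $u_i$. The argument for \eqref{box}, followed by integration in the last variable, gives
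\[
|\hat\mu_y(\xi)|^{2^j}\lesssim\E\exp\big(-c|\xi|^2|T[u]|^2\big)
\]
for some $c>0$.

Lemma~\ref{tensor} holds with $\rho=pn^k+1$. By homogeneity it also holds for Gaussian $u_i$. Hence $\int_\D|\hat\mu_y(\xi)|^p\,dy\lesssim(1+|\xi|)^{-\rho}$. The variable $\xi$ ranges over a space of dimension at most $n^k<\rho/p$. By Minkowski's inequality, $\Lambda_j(y)=\int|\hat\mu_y(\xi)|\,d\xi$ belongs to $L^p(\D)$.

The law of $W^*D^jf(y)$ has density at most $\Lambda_j(y)$. The event $|W|\le1$ has a fixed positive probability, and on it $\kappa(W^*D^jf(y))\le\sigma(y)$ for some $j$. Since $n\ge9k$, Lemma~\ref{generic} gives $1\lesssim\sigma(y)\sum_j\Lambda_j(y)$ for almost every $y$. This proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first extend Theorem~\ref{expsum} to a whole piece of the boundary by summing along sublattices. The passage from there to the remainder is standard.

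\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $t$ is large. Let $f$ and $\D$ be as in Section~\ref{nondeg}, and put $g(x)=tf(x/t)$. Let $w$ be real, smooth and supported in the interior of $\D$. We show that if $\iota_k(\B)$ is large in terms of $k$, then
\begin{equation}\label{whole}
\sum_h\psi(h/H)\sum_{x\in\Z^{d-1}}w(x/t)e(hg(x))\lesssim t^{d-1}K^{-2}
\end{equation}
for $\psi$, $H$ and $K$ as in Section~\ref{sums}.

The function $\tilde\sigma=\min(1,\max(\sigma,t^{-1/3}))$ is Lipschitz uniformly in $t$. Take a Whitney covering of the support of $w$ by balls $X_i$ with centres $y_i$ and radii $c\sigma_i$, where $\sigma_i=\tilde\sigma(y_i)$ and $c$ is small. The balls $2X_i$ lie in $\D$ and have bounded overlap, and $\tilde\sigma\asymp\sigma_i$ on $2X_i$. Write $w=\sum w_i$, with $w_i$ supported in $X_i$ and $D^\ell w_i\lesssim\sigma_i^{-\ell}$. By Proposition~\ref{rank} it is enough to find $p=p(k)\ge2^k$ such that $w_i$ contributes
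\begin{equation}\label{piece}
\lesssim t^{d-1}|X_i|\,\sigma_i^{-p}K^{-2}.
\end{equation}
We can then take $\rho(k)=2^k(pn^k+3)$.

If $\sigma_i=t^{-1/3}$, then \eqref{piece} is trivial for $p\ge6k$, since $HK^2\le t^{2k}$. Otherwise $\sigma(y_i)\ge\sigma_i$. Take $W$ attaining the maximum in $\sigma(y_i)$, and let $W'$ be an integer matrix nearest to $C\sigma_i^{-1}W$, with $C$ large. Then $|W'|\lesssim\sigma_i^{-1}$, and $\kappa(W'^*D^jf)\ge1$ on $2X_i$ for $2\le j\le k$. Put $\sigma'=c'\sigma_i^2$ with $c'$ small. Replace $x$ by $x+W'a$, and average over $a\in\Z^n$ with weight proportional to $\chi(a/(\sigma't))$. Only the $O(t^{d-1}|X_i|)$ points $x$ with $x/t\in\frac32X_i$ contribute. For each of them we obtain $O((\sigma't)^{-n})$ times a sum $S$, formed with the functions
\[
y\mapsto f(x/t+W'y),\qquad y\mapsto\chi(y/\sigma')\,w_i(x/t+W'y).
\]
These satisfy \eqref{upper} and \eqref{lower} with $\sigma'$ in place of $\sigma$. Theorem~\ref{expsum} gives \eqref{piece} for $p\ge2(n+C')$. This proves \eqref{whole}.

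By a smooth partition of unity, it now suffices to show that
\[
\sum_{x\in t\B\cap\Z^d}\zeta(x/t)=t^d\int_\B\zeta+O(t^{d-k})
\]
for smooth $\zeta\ge0$ of small support. If the support misses $\partial\B$, this follows from Poisson summation. Otherwise, after permuting and reflecting the coordinates, we may assume that the support lies over the interior of $\D$, and that $\B$ is given on it by $x_d\le f(x_1,\dots,x_{d-1})$.

For $x\in\Z^{d-1}$ the Euler--Maclaurin formula gives
\[
\begin{split}
\sum_{m\le g(x)}\zeta\Big(\frac xt,\frac mt\Big)={}&t\int_{-\infty}^{f(x/t)}\zeta\Big(\frac xt,z\Big)\,dz\\
&+\sum_{i=1}^k\frac{(-1)^i}{i!}\,t^{1-i}\zeta_i\Big(\frac xt\Big)\mathsf B_i(g(x))+O(t^{1-k}).
\end{split}
\]
Here $\zeta_i(y)=\partial_d^{i-1}\zeta(y,f(y))$, and the $\mathsf B_i$ are the periodic Bernoulli functions, with $\mathsf B_1(\theta)=\theta-\lfloor\theta\rfloor-\frac12$. On summing over $x$, the first term yields $t^d\int_\B\zeta+O(t^{d-k})$ by Poisson summation, and the last yields $O(t^{d-k})$.

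Let $H_0$ be the largest power of $2$ not exceeding $t^{k-1}$. Vaaler's inequality (\cite{Vaaler}; see \cite[Theorem A.6]{GK}) states that
\[
\Big|\mathsf B_1(\theta)+\sum_{0<|h|<H_0}\frac{\Theta(h/H_0)}{2\pi ih}e(h\theta)\Big|\le\frac1{2H_0}\sum_{|h|<H_0}\Big(1-\frac{|h|}{H_0}\Big)e(h\theta),
\]
where $\Theta(z)=\pi z(1-|z|)\cot\pi z+|z|$. This function is Lipschitz on $[-1,1]$ and vanishes at $\pm1$. Since $\zeta_1\ge0$, we may use the inequality in the term $i=1$. The frequency $h=0$ contributes $O(t^{d-k})$. Split the other frequencies smoothly into dyadic blocks $|h|\asymp H\le H_0$. Each block is $O(1/H)$ times a sum as in \eqref{whole}, or its conjugate. Together the blocks contribute
\[
\lesssim\sum_{H\le H_0\text{ dyadic}}\frac{t^{d-1}}{H}\Big(\frac{H}{t^{k-1}}\Big)^2\lesssim t^{d-k}.
\]
For $i\ge2$ we use $\mathsf B_i(\theta)=-i!\sum_{h\ne0}(2\pi\sqrt{-1}\,h)^{-i}e(h\theta)$. The blocks with $H\le H_0$ are estimated in the same way, and the others trivially by $O(t^{d-2}/H_0)$. This completes the proof.
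\end{proof}

\section{Proof of Corollary \ref{cor}}\label{examples}

We need a lower bound for the contact index. In this section $n\le d$ is any even integer.

\begin{lemma}\label{criterion}
Let $F$ be smooth near $\partial\B$, with $F=0$ and $DF\ne0$ on $\partial\B$. Suppose that for every $x\in\partial\B$ there is a linear map $W:\R^n\to\R^d$ with $\kappa(W^*D^kF(x))>0$. Then $\iota_k(\B)\ge n/(k2^k)-2$.
\end{lemma}

\begin{proof}
By compactness we may work in a small ball $X$ on which $\kappa(W^*D^kF)\gtrsim1$ for one injective $W$. Let $p$ have degree less than $k$. For $x\in X$, let $E$ be the set of $a\in\R^n$ such that $x+Wa\in X$ and $|D(F-p)(x+Wa)|\lesssim\eta$. Put $\tau=\eta^{1/k}$. Apply the Cauchy--Schwarz inequality $k-1$ times in each cube of a grid of side $\tau$, and then H\"older's inequality over the cubes. We get
\[
|E|^{2^{k-1}}\lesssim\meas\Big\{(a,u):|u_i|_\infty\le1,\ a+\tau\sum_{i\in I}u_i\in E\text{ for all }I\subset[k-1]\Big\}.
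\]
Differencing $k-1$ times annihilates $Dp$. So for such $(a,u)$,
\[
|(W^*D^kF(x+Wa))[u]|\lesssim\eta\tau^{1-k}+\tau\lesssim\tau.
\]
By \eqref{sublevel}, $|E|\lesssim\eta^{n/(k2^k)}$. By Fubini's theorem the same bound holds for the measure of $\{x\in X:|D(F-p)|\lesssim\eta\}$.

On $\partial\B$ we have $DF=\lambda\mathbf n$ with $\lambda$ bounded. Divide $E(p,\eta)$ into $O(1/\eta)$ pieces on each of which $\lambda$ is within $\eta$ of a constant $\lambda_0$. If $p$ lies in a bounded set, then $|D(F-\lambda_0p)|\lesssim\eta$ on the $\eta$-neighbourhood of such a piece. So the piece has area $\lesssim\eta^{n/(k2^k)-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $n\in\{d-1,d\}$ be even, and let $W$ be a coordinate embedding. Consider the bodies which have a defining function $F$ with $\kappa(W^*D^kF)>0$ on $\partial\B$. They form an open set, and for large $d$ Lemma~\ref{criterion} and Theorem~\ref{main} apply to them. To see that they are dense, add a small form of degree $k$ to any defining function. Cover a compact neighbourhood of $\partial\B$ by $O(\eta^{-d})$ balls of radius $\eta$. By Lemma~\ref{generic}, the forms for which the condition fails somewhere in this neighbourhood have measure $O(\eta^{n^2/8-nk-d})$. Letting $\eta\to0$, we see that they form a null set when $d$ is large.

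(ii) Fix an even $n\ge9k$ with $n/(k2^k)-2>\rho(k)$. The $k$-linear symmetric forms on $\R^n$ with $\kappa=0$ make up a semialgebraic null set. So they lie in the zero set of a nonzero polynomial $\mathcal Q$. The main theorem of Bik, Draisma and Eggermont \cite{BDE} says that a proper Zariski closed condition on forms of degree $k$ which is preserved by all linear substitutions implies bounded strength. In particular there is $s=s(k)$ such that any form $T$ on $\R^d$ with $\mathcal Q(W^*T)=0$ for all $W$ is, as a polynomial, a sum of $s$ products of two forms of positive degree. Such a form is singular at the common zeros of the $2s$ factors, and these include a nonzero complex point if $d>2s$. Hence for large $d$ we have $\kappa(W^*D^kF)>0$ for some $W$, and Lemma~\ref{criterion} applies.

(iii) If $p$ has degree less than $2$, then $Dp$ is constant. Since the Gauss map is a diffeomorphism, $\iota_2(\B)\ge d-1$.
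\end{proof}

{\it Remarks:} 1) Let $F(x)=|x|^2+\varepsilon\sum x_i^k-1$, with $\varepsilon>0$ small and rational. Let $\B$ be the component of $\{F\le0\}$ which is close to the unit ball. It is convex with nonzero curvature. By the proof of (ii), $\iota_k(\B)\to\infty$ as $d\to\infty$. If $t$ is an integer and $x\in\Z^d$, then $t^kF(x/t)$ is a rational number with bounded denominator. Hence the number of lattice points does not change between $t$ and $t+ct^{1-k}$, while the volume grows by $\asymp t^{d-k}$. So $P_\B(t)\ne o(t^{d-k})$, and the exponent in Theorem~\ref{main} is best possible. The same example with $k-1$ in place of $k$ shows, for $k\ge3$, that $\iota_k$ cannot be replaced by $\iota_{k-1}$.

2) A large remainder does not force any open piece of $\partial\B$ to be algebraic. If $\B$ is convex, has $0$ as an interior point, and $\partial\B$ contains the sphere $\{|x|=1,\ x_d=0\}$, then $t\,\partial\B$ carries $\gtrsim t^{d-3}$ lattice points for arbitrarily large $t$. So $P_\B(t)\ne o(t^{d-3})$, whatever the rest of the boundary is. Contact along sets of positive codimension must therefore be taken into account.

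\appendix
\section{Quantitative Sard theorem}

The following result is due to Yomdin \cite{Yomdin}; see also \cite[Chapter 9]{YC}.

\begin{lemma}\label{sard}
Let $\D\subset\R^m$ be a closed ball, $\ell\ge2$, and $G\in C^\ell(\D,\R^m)$. Let $\lambda_1\ge\dots\ge\lambda_m\ge0$, and let $X$ be the set of points at which, for every $i$, the $i$th largest singular value of $DG$ is at most $\lambda_i$. Then for $0<\eta\le1$ the set $G(X)$ can be covered by at most
\[
C\sum_{i=0}^m\lambda_1\cdots\lambda_i\,\eta^{-i-(m-i)/\ell}
\]
balls of radius $\eta$. The constant $C$ depends only on $m$, $\ell$, $\D$ and a bound for the $C^\ell$ norm of $G$.
\end{lemma}

\begin{thebibliography}{99}

\bibitem{BG} V. Bentkus, F. G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. 80 (1997), 101--125.

\bibitem{BG2} V. Bentkus, F. G\"otze, \emph{Lattice points in multidimensional bodies}, Forum Math. 13 (2001), 149--225.

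\bibitem{BDE} A. Bik, J. Draisma, R. H. Eggermont, \emph{Polynomials and tensors of bounded strength}, Commun. Contemp. Math. 21 (2019), 1850062; arXiv:1805.01816.

\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A 265 (1962), 245--263.

\bibitem{Gotze} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004), 195--226.

\bibitem{GK} S. W. Graham, G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge Univ. Press, Cambridge, 1991.

\bibitem{GT1} B. Green, T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.

\bibitem{GT2} B. Green, T. Tao, \emph{The distribution of polynomials over finite fields, with applications to the Gowers norms}, Contrib. Discrete Math. 4 (2009), 1--36.

\bibitem{Guo} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. 151 (2012), 83--108.

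\bibitem{Hlawka} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I}, Monatsh. Math. 54 (1950), 1--36.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner, W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic}, arXiv:math/0410522.

\bibitem{KZ} D. Kazhdan, T. Ziegler, \emph{Properties of high rank subvarieties of affine spaces}, Geom. Funct. Anal. 30 (2020), 1063--1096.

\bibitem{KN} E. Kr\"atzel, W. G. Nowak, \emph{Lattice points in large convex bodies II}, Acta Arith. 62 (1992), 285--295.

\bibitem{Lovett} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. 2019, Paper No. 7.

\bibitem{Muller} W. M\"uller, \emph{Lattice points in large convex bodies}, Monatsh. Math. 128 (1999), 315--330.

\bibitem{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018), 205--235.

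\bibitem{Schmidt} W. M. Schmidt, \emph{The density of integer points on homogeneous varieties}, Acta Math. 154 (1985), 243--296.

\bibitem{Vaaler} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. 12 (1985), 183--216.

\bibitem{Yomdin} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\bibitem{YC} Y. Yomdin, G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, Berlin, 2004.

\end{thebibliography}
\end{document}
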